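\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\bC{\overline{C}}
\DeclareMathOperator{\cs}{cs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Brieskorn spheres span a direct summand]{Furuta's Brieskorn spheres span a direct summand of the homology cobordism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the Chern--Simons filtration on instanton Floer homology to attach a piecewise linear function $\Upsilon_Y$ to each integral homology sphere $Y$, and prove that it defines a homomorphism on the homology cobordism group. For Brieskorn spheres it is the Legendre transform of Daemi's $\Gamma$ function. Its changes of slope show that the spheres $\Sigma(p,q,pqn-1)$, $n\ge1$, are a basis of a direct summand. In particular, the homology cobordism group has a $\Z^\infty$ summand which is invisible to involutive Heegaard Floer homology.
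\end{abstract}

\maketitle

\section{Introduction}

The purpose of this note is to carry a construction from knot Floer homology over to Yang--Mills theory, and to use it to split the homology cobordism group $\Theta$ of integral homology $3$--spheres. The construction is the $\Upsilon$ function of Ozsv\'ath--Stipsicz--Szab\'o \cite{OSS}. Borodzik and Hedden \cite{BH} showed that for an $L$--space knot it is a Legendre transform of the function $J$ recording the $d$--invariants of large surgeries (see \cite{Him,Ter} for later work). Seen in this way, the Legendre transform makes a homomorphism out of data which are not additive. We apply this idea to the Chern--Simons functional, with the following result.

\begin{theorem}\label{thm:main}
Any family of Brieskorn spheres $\Sigma(p,q,r)$ with $R(p,q,r)=1$ and with pairwise distinct products $pqr$ is a basis of a direct summand of $\Theta$. In particular, for coprime $p,q\ge2$,
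\[\Theta\cong\bigoplus_{n\ge1}\Z\langle\Sigma(p,q,pqn-1)\rangle\ \oplus\ \Theta'\]
for some subgroup $\Theta'$.
\end{theorem}
\noindent Brieskorn spheres are oriented throughout as links of singularities, and $R$ is the invariant of Fintushel and Stern \cite{FS85}. It equals $1$ exactly when the central vertex of the minimal negative definite plumbing has weight $-2$.

The linear independence of these spheres is a classical theorem of Furuta \cite{Fur} and Fintushel--Stern \cite{FS90}. Their argument does not produce homomorphisms, and it gives no information about divisibility or splittings. The first $\Z^\infty$ summand of $\Theta$ was found much later by Dai--Hom--Stoffregen--Truong \cite{DHST}, using involutive Heegaard Floer homology. To the best of our knowledge, it has remained open whether Furuta's subgroup is a summand.

Heegaard Floer theory is poorly suited to this question. The sphere $\Sigma(p,q,pqn-1)$ is, up to orientation, $1/n$--surgery on the $L$--space knot $T(p,q)$, and the $d$--invariant of this surgery is $-2J(0)$ for every $n\ge1$ \cite{NW}. The involutive theory also misses a great deal:

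\begin{corollary}\label{cor:invisible}
The classes $\Sigma(2,3,12n+5)\#-\Sigma(2,3,5)$, $n\ge1$, are a basis of a direct summand of $\Theta$. Every element of this summand has a locally trivial involutive Heegaard Floer complex.
\end{corollary}

Theorem~\ref{thm:main} rests on a new family of homomorphisms.

\begin{theorem}\label{thm:upsilon}
To each oriented integral homology sphere $Y$ one can associate a continuous function $\Upsilon_Y\colon[0,\frac12)\to\R$ with the following properties:
\begin{itemize}
\item[(a)] {\em (Integrality)} On each compact subinterval, $\Upsilon_Y$ is piecewise linear with finitely many pieces, all of integer slope.
\item[(b)] {\em (Additivity)} $\Upsilon_{Y\#Y'}=\Upsilon_Y+\Upsilon_{Y'}$ and $\Upsilon_{-Y}=-\Upsilon_Y$.
\item[(c)] {\em (Monotonicity)} If there is a smooth cobordism from $Y$ to $Y'$ with $b_1=b^+=0$, then $\Upsilon_Y\le\Upsilon_{Y'}$.
\end{itemize}
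\end{theorem}
\noindent By (c), $\Upsilon_Y$ is an invariant of homology cobordism, and even of rational homology cobordism. By (a) and (b), the change of slope at any point is a homomorphism $\Theta\to\Z$. To evaluate these homomorphisms we prove an analogue of the Borodzik--Hedden theorem, in which Daemi's function $\Gamma_Y$ \cite{Dae} takes the place of $J$.

\begin{theorem}\label{thm:legendre}
If $Y$ is a Brieskorn sphere, then
\[\Upsilon_Y(t)=\max_{k\in\Z_{\ge0}}\bigl(kt-\Gamma_Y(k)\bigr).\]
\end{theorem}

The closest earlier work is that of Daemi \cite{Dae} and of Nozaki--Sato--Taniguchi \cite{NST}, who extracted real-valued homology cobordism invariants from the Chern--Simons filtration. Their invariants are not additive. We use the Chern--Simons functional and the Floer degree together, in the way that Livingston \cite{Liv} uses the two filtrations of the knot Floer complex. The underlying complex is the equivariant one of Donaldson \cite{Don} and Fr{\o}yshov \cite{Fro}. Our treatment of connected sums follows the ideas of Fukaya \cite{Fuk} and Donaldson \cite[Section 7.4]{Don}, written with differential forms in the manner of Austin--Braam \cite{AB}. Daemi and Scaduto \cite{DS} proved a filtered connected sum theorem for singular instantons. We take the analysis of instanton moduli spaces from the literature, and derive from it the particular identity that we need.

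\section{Review of instanton Floer theory}\label{sec:review}

We refer to \cite[Chapters 4, 5 and 7]{Don} and \cite{Dae,ME} for the analytic facts in this section. Coefficients are real and $G=SO(3)$. Moduli spaces carry their usual coherent orientations, and products obey the Koszul sign rule.

Let $Y$ be an oriented integral homology sphere with a metric and a base point. Consider $SU(2)$ connections on $Y$ modulo gauge transformations of degree zero. The remaining gauge transformations act through an infinite cyclic group with generator $y$. We normalize the Chern--Simons functional so that it vanishes at the product connection $\theta$, and so that $y$ raises it by $1$.

Let $\cs$ be the functional obtained by adding a holonomy perturbation $\pi$, again with $\cs(\theta)=0$. Call $\pi$ \emph{admissible} if the critical points are nondegenerate, the only reducible ones are the $y^j\theta$, and all spaces of downward gradient trajectories are regular. There are arbitrarily small admissible perturbations. The critical points form finitely many $y$--orbits. Each critical point $a$ has a degree $|a|\in\Z$, with $|\theta|=0$ and $|ya|=|a|+8$. The letters $\alpha,\beta,\gamma$ will denote irreducible critical points.

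Let $M(a,b)$ be the compactified space of nonconstant trajectories from $a$ to $b$, modulo translation. It is empty unless $\cs(a)>\cs(b)$, and
\[\dim M(\alpha,\beta)=|\alpha|-|\beta|-1,\quad \dim M(\alpha,\theta)=|\alpha|-1,\quad \dim M(\theta,\beta)=-|\beta|-4.\]
We use the first kind of space up to dimension $6$ and the other two up to dimension $3$. In this range they are compact manifolds with corners. Their faces are the products $M(a,\gamma)\times M(\gamma,b)$ and, in the case of $M(\alpha,\beta)$, the products
\begin{equation}\label{eq:redface}
M(\alpha,y^j\theta)\times G\times M(y^j\theta,\beta),
\end{equation}
where $G$ is the gluing parameter.

Frames at a base point form a principal $G$--bundle $P$ over each moduli space. Fix a frame for each irreducible critical point, compatibly with $y$. Parallel transport then gives one trivialization of $P$ for each irreducible limit. Over $M(\alpha,\beta)$ the two trivializations differ by a holonomy map to $G$. This map is multiplicative on the faces $M(\alpha,\gamma)\times M(\gamma,\beta)$, and it restricts to a diffeomorphism on each copy of $G$ in \eqref{eq:redface}. As usual, we remove collars and deform the holonomy maps slightly, so that these identifications are smooth and exact.

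A \emph{path of connections} on a $G$--bundle over $M$ is a connection on its pullback to $M\times[0,1]$ which is constant near both ends. Integrating the Pontryagin form over $[0,1]$ gives the \emph{transgression} $\eta\in\Omega^3(M)$ of the path. We use three of its properties.
\begin{itemize}
\item[(T1)] It is additive under concatenation. It is unchanged by reparametrizations, even those depending on the point of $M$, so we ignore parametrizations.
\item[(T2)] Its differential is the difference of the Pontryagin forms of the two ends.
\item[(T3)] If the ends are two trivializations differing by $h\colon M\to G$, then $\eta$ represents the pullback under $h$ of a fixed nonzero class in $H^3(G)$. We scale the Pontryagin form so that this class has integral $1$.
\end{itemize}
Since connections form an affine space, a path given over part of $\partial M$ extends over $M$ with the prescribed ends.

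Over each $M(\alpha,\beta)$ choose a path from the trivialization at $\beta$ to the trivialization at $\alpha$. Do so $y$--invariantly and by induction on dimension, so that on each face $M(\alpha,\gamma)\times M(\gamma,\beta)$ it is the concatenation of the paths on the factors. Its transgression $\eta_{\alpha\beta}$ is closed.

Let $\F=\R(\!(y^{-1})\!)$, and let $C$ be the finite-dimensional $\F$--vector space spanned by the irreducible critical points. Define
\begin{align*}
d\alpha&=\sum_\beta\#M(\alpha,\beta)\,\beta, & U\alpha&=\sum_\beta\Bigl(\int_{M(\alpha,\beta)}\eta_{\alpha\beta}\Bigr)\beta,\\
D_1\alpha&=\sum_j\#M(\alpha,y^j\theta)\,y^j\theta, & D_2\theta&=\sum_\beta\#M(\theta,\beta)\,\beta.
\end{align*}
The counts are over spaces of dimension $0$ and the integrals over spaces of dimension $3$. Thus $d$ and $D_1$ have degree $-1$, while $U$ and $D_2$ have degree $-4$. Up to a nonzero factor and chain homotopy, $U$ is the familiar action of the point class. The one-dimensional moduli spaces give $d^2=0$, $D_1d=0$ and $dD_2=0$. Stokes' theorem for $\eta_{\alpha\beta}$ on the four-dimensional ones, with (T1) and (T3), gives
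\[dU-Ud=D_2D_1.\]

Set $\bC(Y)=C\oplus\chi C\oplus\F\theta$, where $\chi\alpha$ is a new generator with $|\chi\alpha|=|\alpha|+3$ and $\cs(\chi\alpha)=\cs(\alpha)$. Regard $\chi$ as an operator which kills $\chi C$ and $\theta$, and put
\[\tilde d\alpha=d\alpha+\chi U\alpha+D_1\alpha,\qquad \tilde d(\chi\alpha)=-\chi d\alpha,\qquad \tilde d\theta=\chi D_2\theta.\]
Then $\partial=\tilde d+\chi$ makes $\bC(Y)$ a $\Z/4$--graded complex over $\F$. It is the equivariant instanton complex with the equivariant parameter set equal to $1$.

By a \emph{generator} we mean one of the elements $\alpha$, $\chi\alpha$, $y^j\theta$, with its integer degree. An element of $\bC(Y)$ is a formal real combination of generators whose degrees are bounded above.

Reversing the orientation of $Y$ reverses all trajectories and paths. It replaces $\cs(\alpha)$ by $-\cs(\alpha)$ and $|\alpha|$ by $-|\alpha|-3$. After changing the signs of some generators, $\bC(-Y)$ is therefore the $\F$--dual of $\bC(Y)$. The pairing matches $\alpha$ with $\chi\alpha$, $\chi\alpha$ with $\alpha$, and $\theta$ with $\theta$. Matched generators have opposite degrees and opposite values of $\cs$.

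\section{The $\Upsilon$ function for a homology sphere $Y$}

\begin{lemma}\label{lem:xi}
The homology of $\bC(Y)$ is one-dimensional over $\F$. It is generated by the cycle
\[\xi=\theta-(1+U)^{-1}D_2\theta,\]
and all terms of $\xi$ other than $\theta$ have negative degree.
\end{lemma}
\begin{proof}
The component of $\partial$ from $C$ to $\chi C$ is $\chi(1+U)$. Since $U$ lowers degree, the geometric series inverts $1+U$. Hence $C\oplus\partial C$ is an acyclic subcomplex with quotient $\F\theta$. The boundary $\partial\theta$ lies in this subcomplex, so it equals $\partial a$ for a unique $a\in C$. Comparing components in $\chi C$ gives $(1+U)a=D_2\theta$.
\end{proof}

For $t\in[0,\frac12)$ define the \emph{level} of a generator $g$ by
\[\ell_t(g)=\cs(g)-\tfrac t4\,|g|.\]
Multiplication by $y$ raises the level by $1-2t>0$. So the maximum of the levels of the generators occurring in a nonzero element $z$ exists, and we denote it by $\ell_t(z)$. Let $V\subset\bC(Y)$ be the part of degree $0$ modulo $4$, and let $B\subset V$ be the subspace of boundaries.

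\begin{definition}
For an admissible perturbation $\pi$, set
\[\Upsilon_{Y,\pi}(t)=-\min\{\ell_t(z)\colon z\in\xi+B\}.\]
\end{definition}
\noindent The metric and the paths of connections are suppressed from the notation.

\begin{lemma}\label{lem:dual}
The minimum is attained, $\Upsilon_{Y,\pi}$ is continuous, and $\Upsilon_{-Y,-\pi}=-\Upsilon_{Y,\pi}$.
\end{lemma}
\begin{proof}
For $f\in\F$ let $\nu(f)$ be $1-2t$ times the top exponent of $y$ in $f$. Call a basis $e_1,\dots,e_N$ of $V$ \emph{orthogonal} if
\begin{equation}\label{eq:orth}
\ell_t\Bigl(\sum f_ie_i\Bigr)=\max_i\bigl(\nu(f_i)+\ell_t(e_i)\bigr)\quad\text{for all }f_i\in\F.
\end{equation}
A basis of generators is orthogonal. If $v=\sum f_ie_i$ is nonzero and the maximum in \eqref{eq:orth} occurs at $i$, then replacing $e_i$ by $v$ gives another orthogonal basis. Gaussian elimination with this choice of pivots produces an orthogonal basis in which $e_1,\dots,e_m$ span $B$ and $e_{m+1}\in\xi+B$. The minimum is then attained at $e_{m+1}$.

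Now take \eqref{eq:orth} in a fixed basis of generators and divide by $1-2t$. It shows that $\ell_t(z)/(1-2t)$ is continuous in $t$, uniformly in $z$. So the minimum is continuous.

Finally, the cycles of $\bC(-Y)$ in degree $0$ are the functionals $\lambda$ on $V$ which vanish on $B$. The pairing of $\xi_{-Y}$ with $\xi_Y$ is $1$, because neither involves generators of the form $\chi\alpha$. The cycles homologous to $\xi_{-Y}$ are thus exactly those with $\lambda(\xi_Y)=1$. The level of a functional is
\[\ell_t(\lambda)=\max_{v\ne0}\bigl(\nu(\lambda(v))-\ell_t(v)\bigr),\]
as one sees in a basis of generators. Hence the basis dual to $(e_i)$ is orthogonal, with levels $-\ell_t(e_i)$. The functionals in question are the sums of $e_{m+1}^*$ and a combination of the later $e_i^*$. Their least level is $-\ell_t(e_{m+1})$.
\end{proof}

\section{Connected sums and definite cobordisms}

All properties of $\Upsilon$ will follow from one construction, applied to $4$--manifolds with two or three boundary components.

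\begin{proposition}\label{prop:Phi}
Let $W$ be a compact connected oriented smooth $4$--manifold with $b_1=b^+=0$, whose boundary is $-Y_1\sqcup\dots\sqcup-Y_r$ for homology spheres $Y_i$. Suppose that $r=2$, or that $r=3$ and $H_1(W;\Z)=0$. Fix $\varepsilon>0$. For all sufficiently small admissible perturbations $\pi_i$ there is an $\F$--linear map
\[\Phi\colon\bC(Y_1)\otimes\dots\otimes\bC(Y_r)\to\F\]
with the following properties. Here $g=g_1\otimes\dots\otimes g_r$ is a product of generators and $|g|=\sum|g_i|$.
\begin{itemize}
\item[(a)] $\Phi\circ\partial=0$.
\item[(b)] $\Phi(\theta\otimes\dots\otimes\theta)=c$, where $c=|H_1(W;\Z)|$.
\item[(c)] $\Phi(g)\in\R\,y^j$ if $|g|=8j$, and $\Phi(g)=0$ if $8\nmid|g|$.
\item[(d)] If $|g|=0$ and $\Phi(g)\ne0$, then $\sum\cs(g_i)\ge-\varepsilon$.
\end{itemize}
\end{proposition}

\begin{proof}
Attach ends $(-\infty,0]\times Y_i$ to $W$ and extend the metrics. Choose a base point $w$, and rays from $w$ running out the ends along the base points of the $Y_i$. Extend the $\pi_i$ to a small generic perturbation of the instanton equation.

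Let $a_1,\dots,a_r$ be critical points, of which $m\ge1$ are irreducible. Let $M=M(a_1,\dots,a_r)$ be the compactified moduli space with these limits, whose topological energy is the sum of their Chern--Simons values. It is regular, and
\[\dim M=\sum|a_i|+3m-3.\]
It does not change if one $a_i$ is multiplied by $y$ and another by $y^{-1}$, and all choices below respect this. If the perturbations are small and $M$ is nonempty, the energy identity gives
\begin{equation}\label{eq:energy}
\sum\cs(a_i)\ge-\varepsilon;
\end{equation}
see \cite{Dae,NST}.

\smallskip
\noindent\emph{Step 1: the faces.} We use only the spaces with $\dim M\le3m-2\le7$. In the dimension count for a broken limit, a break at an irreducible costs at least $1$, a break at a reducible at least $4$, and a bubble $8$. A break at a reducible, along an end whose limit is also reducible, costs at least $8$.

The piece on $W$ has index at least $0$ if it has an irreducible limit, and at least $-3$ otherwise. In the second case each of the $m$ irreducible ends contains a reducible break, so $\dim M\ge4m-3$. This forces $m=1$ and $\dim M=1$. It follows that there are no bubbles, and at most one reducible break. The faces of $M$ are of three kinds. In each, $M''$ is a space of trajectories on one end, say the $j$-th, and $M'$ is the moduli space on $W$ with $a_j$ replaced by the breaking point.
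\begin{itemize}
\item[(I)] Breaking at an irreducible $\beta$ gives the face $M'\times M''$, where $M''=M(a_j,\beta)$.
\item[(II)] If $m\ge2$ and $a_j$ is irreducible, breaking at a reducible $y^k\theta$ gives the face $P'\times M''$. Here $M''=M(a_j,y^k\theta)$, and $P'\to M'$ is the bundle of frames at $w$, which records the gluing parameter.
\item[(III)] If $m=\dim M=1$ and $a_j$ is the irreducible limit, there are further ends, counted by $c\cdot\#M(a_j,y^k\theta)$.
\end{itemize}
When $H_1(W;\Z)=0$, the ends (III) come from gluing to the trivial connection, which is unobstructed since $b^+=0$. For $r=2$ and general $H_1(W;\Z)$, the count with the factor $c$ is the standard formula for the interaction of $D_1$ and $D_2$ with a cobordism map \cite{Fro,Dae,NST}. The factors $M'$ in (I) and (II) lie in our range of dimensions, and never have ends of type (III).

\smallskip
\noindent\emph{Step 2: the forms.} Let $P\to M$ be the bundle of frames at $w$. Choose a connection $\nabla$ on $P$. For each irreducible $a_i$, choose a path from $\nabla$ to the trivialization given by the $i$-th ray. We make these choices by induction on $\dim M$, subject to the following rules.

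On faces of types (I) and (II), the bundle $P$ is pulled back from $M'$. We require that $\nabla$, and the paths with $i\ne j$, are pulled back as well. On a face of type (I) with $a_j$ irreducible, the $j$-th path is the concatenation of the $j$-th path on $M'$ with the path on $M''$ chosen in Section~\ref{sec:review}. On a face of type (II), the $j$-th path is any extension of what the adjacent faces of type (I) prescribe.

These rules agree on corners, because they already hold on the factors and because two faces of type (II) never meet. So the data extend over $M$. Let $\eta_i\in\Omega^3(M)$ be the transgression of the $i$-th path. By (T2), the differences $\eta_i-\eta_l$ are closed.

\smallskip
\noindent\emph{Step 3: the definition of $\Phi$.} Adjoin to $\Omega^*(M)$ an exterior variable $u$ of degree $3$, and let $\iota=\partial/\partial u$. Given $g$, let $M$ be the moduli space of its underlying critical points. Put
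\[\omega_i=\begin{cases}u+\eta_i&\text{if }g_i=\alpha_i,\\ 1&\text{if }g_i=\chi\alpha_i\text{ or }g_i\text{ is reducible,}\end{cases}\qquad \sigma(g)=\iota(\omega_1\cdots\omega_r).\]
Let $s$ be the number of indices of the first kind, so that $\dim M=|g|+3s-3$. If $s=0$ then $\sigma(g)=0$. Otherwise fix an index $i$ of the first kind. The form $\sigma(g)$ is unchanged by the substitution $u\mapsto u-\eta_i$. Up to sign, it is therefore the product of the forms $\eta_l-\eta_i$ over the remaining indices $l$ of the first kind. In particular, it is closed of degree $3s-3$.

For $|g|=0$ and $m\ge1$ define
\[\Phi(g)=\int_M\sigma(g).\]
Define $\Phi$ on products of reducibles by (b), and extend by (c) and $\F$--linearity. Property (d) follows from \eqref{eq:energy}. To prove (a), it remains to show that $\Phi(\chi g)=0$ when $|g|=-3$, and that $\Phi(\tilde dg)=0$ when $|g|=1$. In both cases $m\ge1$.

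\smallskip
\noindent\emph{Step 4: $\Phi(\chi g)=0$.} All terms of $\chi g$ have the same underlying critical points as $g$. Replacing $\alpha_i$ by $\chi\alpha_i$ replaces $\omega_i$ by $1=\iota(\omega_i)$. By the Leibniz rule,
\[\Phi(\chi g)=\int_M\iota^2(\omega_1\cdots\omega_r)=0.\]

\smallskip
\noindent\emph{Step 5: $\Phi(\tilde dg)=0$.} If $s=0$, every term of $\tilde dg$ has $s=0$ and $m\ge1$, so there is nothing to prove. Otherwise $\dim M=3s-2\le3m-2$, and Stokes' theorem gives $\int_{\partial M}\sigma(g)=0$. We compute the contribution of each face by integrating first over the fibers of its projection to $M'$.

Consider a face of type (I). If $g_j$ is $\chi\alpha_j$ or a reducible, then $\sigma(g)$ is pulled back from $M'$. Only faces with $\dim M''=0$ contribute, and they give the terms of $\Phi(\tilde dg)$ coming from $-\chi d\alpha_j$ or from $\chi D_2$, respectively. If $g_j=\alpha_j$, then (T1) gives $\omega_j=\omega_j'+\eta_{\alpha_j\beta}$, where $\omega'_j$ is the corresponding element on $M'$. The integral of $\omega_j$ over $M''$ is $\#M''\cdot\omega_j'$ in dimension $0$, is $\int_{M''}\eta_{\alpha_j\beta}$ in dimension $3$, and is zero in all other dimensions. These are the terms coming from $d\alpha_j$ and $\chi U\alpha_j$.

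Consider a face of type (II). Its fibers over $M'$ are $G\times M''$, and all $\omega_i$ with $i\ne j$ are pulled back from $M'$. The contribution is zero unless $g_j=\alpha_j$ and $\dim M''=0$. In that case, on each copy of $G$ the $j$-th path joins the constant trivialization to the tautological one. By (T3), the integral of $\omega_j$ over the fiber is $\#M''$. This gives the term coming from $D_1\alpha_j$.

Finally, if $m=1$, then $\sigma(g)=1$, and by (b) the ends of type (III) give the term coming from $D_1\alpha_j$.

Every term of $\Phi(\tilde dg)$ has now appeared exactly once. The boundary orientations are those which give the Koszul signs in the differential of the tensor product. Hence $\Phi(\tilde dg)=0$.
\end{proof}

\begin{corollary}\label{cor:ineq}
In the situation of Proposition~\ref{prop:Phi},
\[\sum_{i=1}^r\Upsilon_{Y_i,\pi_i}(t)\le\varepsilon\qquad\text{for all }t\in[0,\tfrac12).\]
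\end{corollary}
\begin{proof}
By Lemma~\ref{lem:xi} and properties (b) and (c), $\Phi(\xi_1\otimes\dots\otimes\xi_r)$ equals $c$ plus negative powers of $y$. Let $z_i$ be any cycles homologous to the $\xi_i$. By (a), $\Phi(z_1\otimes\dots\otimes z_r)$ is the same series, so its constant term is nonzero. By (c) there are generators $g_i$ occurring in the $z_i$ with $\sum|g_i|=0$ and $\Phi(g_1\otimes\dots\otimes g_r)\ne0$. Then (d) gives
\[\sum\ell_t(z_i)\ge\sum\ell_t(g_i)=\sum\cs(g_i)\ge-\varepsilon.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upsilon}]
Apply Corollary~\ref{cor:ineq} to $[0,1]\times Y$, with different choices at the two ends. By Lemma~\ref{lem:dual},
\[|\Upsilon_{Y,\pi}-\Upsilon_{Y,\pi'}|\le\varepsilon\]
for all sufficiently small $\pi$ and $\pi'$. So $\Upsilon_{Y,\pi}$ converges uniformly as $\pi\to0$. The limit $\Upsilon_Y$ is continuous, does not depend on the metric or the other choices, and satisfies $\Upsilon_{-Y}=-\Upsilon_Y$. In the limit, Corollary~\ref{cor:ineq} becomes
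\begin{equation}\label{eq:limit}
\sum\Upsilon_{Y_i}\le0.
\end{equation}
For $r=2$ this is (c).

For (b), let $W$ be the boundary connected sum of $[0,1]\times Y$ and $[0,1]\times Y'$. It has $H_1=H_2=0$ and boundary $-Y\sqcup-Y'\sqcup(Y\#Y')$. Applying \eqref{eq:limit} to $W$ and to $-W$ gives $\Upsilon_{Y\#Y'}=\Upsilon_Y+\Upsilon_{Y'}$.

It remains to prove (a). Take $\pi_n\to0$. There is a constant $A$ such that
\begin{equation}\label{eq:bound}
\bigl|\cs(g)-\tfrac18|g|\bigr|\le A
\end{equation}
for all $n$ and all generators $g$. Indeed, the left side is $y$--invariant. Modulo $y$, any sequence of critical points for the $\pi_n$ has a subsequence converging to a flat connection. Along such a subsequence the degree is bounded, since only finitely many eigenvalues of the Hessian are near zero.

Fix $t_0<\frac12$. For $t\in[0,t_0]$ we have $\Upsilon_{Y,\pi_n}(t)=kt-\cs(g)$ for some generator $g$, of degree $4k$ with $k\in\Z$. These values are bounded uniformly in $n$ and $t$. By \eqref{eq:bound} they differ from $k(t-\frac12)$ by at most $A$. Hence $k$ and $\cs(g)$ are uniformly bounded.

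Letting $n\to\infty$ along a subsequence, we find $\Upsilon_Y(t)=kt-v$, where $v$ is the Chern--Simons value of a flat connection and both $k$ and $v$ are bounded independently of $t$. There are only finitely many such values $v$ modulo $\Z$. So the graph of $\Upsilon_Y$ over $[0,t_0]$ lies in finitely many lines of integer slope. Since $\Upsilon_Y$ is continuous, (a) follows.
\end{proof}

\section{The $\Gamma$--function for a Brieskorn sphere}

Let $Y=\Sigma(p,q,r)$ and put $\tau=1/(4pqr)$. We use two facts from \cite{FS90}; see also \cite{KK}.
\begin{itemize}
\item[(B1)] The irreducible flat connections on $Y$ are nondegenerate, and all have odd degree.
\item[(B2)] Their Chern--Simons values have the form $e^2\tau$ modulo $\Z$, with $e\in\Z$.
\end{itemize}
By (B1) we may use small perturbations which vanish near the flat connections and create no new critical points. Then $\cs$ takes its unperturbed values on the generators, and $d=D_2=0$ by parity.

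In this situation Daemi's function \cite{Dae} has the following description. We have $\Gamma_Y(0)=0$. For $k\ge1$, consider the real combinations $a$ of irreducible critical points of degree $4k-3$ such that
\begin{equation}\label{eq:gamma}
D_1U^ja=0\ \text{ for }0\le j<k-1,\qquad D_1U^{k-1}a\ne0.
\end{equation}
Let $\cs(a)$ be the largest value of $\cs$ on a term of $a$. Then $\Gamma_Y(k)$ is the least value of $\cs(a)$, for small $\pi$, and is $\infty$ if there is no such $a$. The latter is the case for $k>\dim_\F C$.

\begin{proof}[Proof of Theorem~\ref{thm:legendre}]
Here $\xi=\theta$. Write $C_1$ for the part of $C$ of degree $1$ modulo $4$. By (B1), $V=\F\theta\oplus\chi C_1$ and $B=\partial C_1$. Identify $\F\theta$ with $\F$, and define $\lambda\colon V\to\F$ by
\[\lambda(\theta)=1,\qquad\lambda(\chi a)=-D_1(1+U)^{-1}a=-\sum_{j\ge0}(-1)^jD_1U^ja.\]
Since $\partial a=\chi(1+U)a+D_1a$, the kernel of $\lambda$ is $B$. Thus $\xi+B=\lambda^{-1}(1)$.

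If $a$ has degree $4k-3$, then $D_1U^ja$ is a real multiple of $y^{(k-1-j)/2}$, and it vanishes when $k-1-j$ is odd. So the leading term of $\lambda(\chi a)$ is a nonzero constant exactly when $k\ge1$ and \eqref{eq:gamma} holds. In that case $\chi a/\lambda(\chi a)$ lies in $\xi+B$ and has level $\cs(a)-kt$. The cycle $\theta$ has level $0$. Hence $\Upsilon_{Y,\pi}(t)\ge kt-\Gamma_Y(k)$ for all $k\ge0$.

Conversely, suppose that $\lambda(z)=1$. For some generator $g$ occurring in $z$, the series $\lambda(g)$ has a nonzero constant term. Its top exponent $j$ is then nonnegative. The generator $y^{-j}g$ is either $\theta$, or $\chi\alpha$ with $\alpha$ satisfying \eqref{eq:gamma} for some $k\ge1$. Therefore
\[\ell_t(z)\ge\ell_t(g)\ge\ell_t(y^{-j}g)\ge\min_{k\ge0}\bigl(\Gamma_Y(k)-kt\bigr).\]
Letting $\pi\to0$ completes the proof.
\end{proof}

\begin{example}
For the Poincar\'e sphere, $\Gamma(1)=\frac1{120}$, $\Gamma(2)=\frac{49}{120}$ and $\Gamma(k)=\infty$ for $k\ge3$ \cite{Dae}. Hence
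\[\Upsilon_{\Sigma(2,3,5)}(t)=\begin{cases}0&t\in[0,\frac1{120}]\\ t-\frac1{120}&t\in[\frac1{120},\frac25]\\ 2t-\frac{49}{120}&t\in[\frac25,\frac12).\end{cases}\]
\end{example}

In general we need only the first change of slope. There are unique integers $0<p'<p$, $0<q'<q$, $0<r'<r$ for which
\begin{equation}\label{eq:b}
b=\frac1{pqr}+\frac{p'}p+\frac{q'}q+\frac{r'}r
\end{equation}
is an integer, and $R(p,q,r)=2b-3$ by \cite{NZ}. The following is Daemi's refinement of the argument of Fintushel--Stern and Furuta. It involves only $D_1$, and not $U$.

\begin{proposition}[\cite{Dae}; see also \cite{NST}]\label{prop:daemi}
If $R(p,q,r)>0$, then $\Gamma_{\Sigma(p,q,r)}(1)=1/(4pqr)$.
\end{proposition}

To obtain a summand we must know that the slope changes by exactly $1$ at this point.

\begin{proposition}\label{prop:kink}
If $Y=\Sigma(p,q,r)$ has $R(p,q,r)=1$, then
\[\Upsilon_Y(t)=\max(0,t-\tau)\qquad\text{for }t\in[0,2\tau].\]
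\end{proposition}
\begin{proof}
We claim that $\Gamma_Y(k)\ge(2k-1)\tau$ for $k\ge1$. Suppose $a$ satisfies \eqref{eq:gamma}. Since $D_1U^{k-1}a\ne0$, there is a chain of trajectories
\[\alpha_k\to\alpha_{k-1}\to\dots\to\alpha_1\to\theta\]
in which $\alpha_k$ is a term of $a$. Thus $\cs(\alpha_k)>\dots>\cs(\alpha_1)>0$. By (B2), each $\cs(\alpha_i)/\tau$ is an integer congruent to a square modulo $4pqr$, and hence to $0$ or $1$ modulo $4$. The positive integers with this property are $1,4,5,8,9,\dots$, and the $k$-th of them is at least $2k-1$. This proves the claim.

For $k\ge1$ and $t\le2\tau$ we now have
\[kt-\Gamma_Y(k)\le(t-\tau)+(k-1)(t-2\tau)\le t-\tau.\]
By Proposition~\ref{prop:daemi}, equality holds for $k=1$. The result follows from Theorem~\ref{thm:legendre}.
\end{proof}

\section{Direct summands}

For $s\in(0,\frac12)$ let
\[j_s(Y)=\Upsilon_Y'(s+)-\Upsilon_Y'(s-).\]
By Theorem~\ref{thm:upsilon}, $j_s\colon\Theta\to\Z$ is a homomorphism. For each $Y$, it is nonzero for only finitely many $s\le\frac14$.

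\begin{proof}[Proof of Theorem~\ref{thm:main}]
List the family as $Y_1,Y_2,\dots$ in order of increasing product, so that the corresponding numbers satisfy $\frac14>\tau_1>\tau_2>\cdots$. Consider the homomorphism
\[\Psi=(j_{\tau_1},j_{\tau_2},\dots)\colon\Theta\to\bigoplus_i\Z.\]
By Proposition~\ref{prop:kink}, $j_{\tau_i}(Y_i)=1$, and $j_{\tau_l}(Y_i)=0$ for $l>i$. So the vectors $\Psi(Y_i)$ form a triangular matrix with ones on the diagonal, and they are a basis of $\bigoplus_i\Z$. It follows that the $Y_i$ are linearly independent, and that $\Theta$ is the direct sum of their span and $\ker\Psi$.

For $r=pqn-1$ we have $r'=r-n$ and $p'/p+q'/q=1+1/(pq)$ in \eqref{eq:b}. Thus $b=2$ and $R=1$, which gives the second statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:invisible}]
By Theorem~\ref{thm:main}, the spheres $\Sigma(2,3,12n+5)$ with $n\ge0$ are a basis of a summand. Subtracting the first from all the others gives another basis, which proves the first statement.

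Each of these spheres has $d$--invariant $2$ and Neumann--Siebenmann invariant $\bar\mu=-1$. By \cite{DM}, the involutive complex of a Seifert sphere with $d=-2\bar\mu$ is locally equivalent to that of $S^3$ with shifted grading. The shift is determined by $d$, so it is the same for all $n$. Since the local equivalence class is a homomorphism on $\Theta$ \cite{HMZ}, it is trivial on the differences.
\end{proof}

There is a similar statement for knots. Let $\mathcal D$ be the subgroup of the smooth concordance group consisting of the classes of knots of determinant one.

\begin{corollary}
Consider pretzel knots $P(-p,q,r)$ with $p,q,r>1$ odd and $qr-pq-pr=-1$, so that the Alexander polynomial is $1$. Any family of these with pairwise distinct products $pqr$ is a basis of a direct summand of $\mathcal D$.
\end{corollary}
\begin{proof}
The double branched cover of a concordance is a rational homology cobordism. By Theorem~\ref{thm:upsilon}, evaluating $j_s$ on double branched covers therefore defines a homomorphism $\mathcal D\to\Z$. The cover of $P(-p,q,r)$ is $\pm\Sigma(p,q,r)$. The relation $qr-pq-pr=-1$ gives $(p',q',r')=(1,q-1,r-1)$ and $b=2$ in \eqref{eq:b}, so $R=1$. The proof of Theorem~\ref{thm:main} now applies without change.
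\end{proof}

\section{Concluding remarks}

We have used only the first change of slope of $\Upsilon_Y$, and this is the reason for assuming that the products $pqr$ are distinct. By Theorem~\ref{thm:legendre}, the later ones are determined by the lower convex hull of the graph of $\Gamma_Y$. They may separate spheres with the same product.

\begin{question}
Do all the Brieskorn spheres with $R=1$ together form a basis of a direct summand of $\Theta$?
\end{question}

The proof of Theorem~\ref{thm:upsilon} shows that each linear piece of $\Upsilon_Y$ has the form $kt-v$, where $v$ is the Chern--Simons value of a flat connection. For Seifert spheres these values are rational. So for irrational $s$ the homomorphism $j_s$ vanishes on the subgroup they generate, and we do not know whether it vanishes on all of $\Theta$. It would also be natural to apply the same construction to the filtered singular instanton complexes of \cite{DS}, and to compare the resulting functions for algebraic knots with those coming from knot Floer homology.

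\begin{thebibliography}{99}

\bibitem{AB} D. Austin and P. Braam, \emph{Equivariant Floer theory and gluing Donaldson polynomials}, Topology 35 (1996).

\bibitem{BH} M. Borodzik and M. Hedden, \emph{The $\Upsilon$ function of $L$--space knots is a Legendre transform}, arXiv:1505.06672.

\bibitem{Dae} A. Daemi, \emph{Chern--Simons functional and the homology cobordism group}, Duke Math. J. 169 (2020).

\bibitem{DS} A. Daemi and C. Scaduto, \emph{Equivariant aspects of singular instanton Floer homology}, Geom. Topol. 28 (2024).

\bibitem{DHST} I. Dai, J. Hom, M. Stoffregen and L. Truong, \emph{An infinite-rank summand of the homology cobordism group}, Duke Math. J. 172 (2023).

\bibitem{DM} I. Dai and C. Manolescu, \emph{Involutive Heegaard Floer homology and plumbed three-manifolds}, J. Inst. Math. Jussieu 18 (2019).

\bibitem{Don} S. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge Tracts in Mathematics 147, 2002.

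\bibitem{FS85} R. Fintushel and R. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. 122 (1985).

\bibitem{FS90} R. Fintushel and R. Stern, \emph{Instanton homology of Seifert fibred homology three spheres}, Proc. London Math. Soc. 61 (1990).

\bibitem{Fro} K. Fr{\o}yshov, \emph{Equivariant aspects of Yang--Mills Floer theory}, Topology 41 (2002).

\bibitem{Fuk} K. Fukaya, \emph{Floer homology of connected sum of homology $3$--spheres}, Topology 35 (1996).

\bibitem{Fur} M. Furuta, \emph{Homology cobordism group of homology $3$--spheres}, Invent. Math. 100 (1990).

\bibitem{HMZ} K. Hendricks, C. Manolescu and I. Zemke, \emph{A connected sum formula for involutive Heegaard Floer homology}, Selecta Math. 24 (2018).

\bibitem{Him} K. Himeno, \emph{New family of hyperbolic knots whose Upsilon invariants are convex}, arXiv:2403.13342.

\bibitem{KK} P. Kirk and E. Klassen, \emph{Chern--Simons invariants of $3$--manifolds and representation spaces of knot groups}, Math. Ann. 287 (1990).

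\bibitem{Liv} C. Livingston, \emph{Notes on the knot concordance invariant Upsilon}, Algebr. Geom. Topol. 17 (2017).

\bibitem{ME} M. Miller Eismeier, \emph{Equivariant instanton homology}, arXiv:1907.01091.

\bibitem{NZ} W. Neumann and D. Zagier, \emph{A note on an invariant of Fintushel and Stern}, Lecture Notes in Math. 1167, 1985.

\bibitem{NW} Y. Ni and Z. Wu, \emph{Cosmetic surgeries on knots in $S^3$}, J. Reine Angew. Math. 706 (2015).

\bibitem{NST} Y. Nozaki, K. Sato and M. Taniguchi, \emph{Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. 26 (2024).

\bibitem{OSS} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, \emph{Concordance homomorphisms from knot Floer homology}, Adv. Math. 315 (2017).

\bibitem{Ter} M. Teragaito, \emph{Hyperbolic $L$--space knots and their Upsilon invariants}, arXiv:2403.15732.

\end{thebibliography}
\end{document}
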